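\documentclass[a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist{noitemsep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oish}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathbb H}
\newcommand{\den}{\operatorname{den}}
\title{Cube-Root Shortcut Sets in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every directed graph has a linear-size shortcut set of hopbound $\Oish(n^{1/3})$, but the known almost-linear-time constructions of that size stop at hopbound $\sqrt n$. This paper closes the gap between the two exponents. For every fixed $\eps>0$ we prove:
\begin{itemize}
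\item A shortcut set with $O(n)$ edges and hopbound $O(n^{1/3+\eps})$ can be computed in randomized time $O(mn^{\eps})$.
\item Every DAG has a \emph{certified} shortcut set with $O(n^{1+\eps})$ edges and hopbound $O(n^{1/3+\eps})$. Here the exponent $1/3$ is optimal.
\item Any $p$ demand pairs have a reachability preserver with $O(n^{1+\eps}+pn^{1/3+\eps})$ edges. Almost-linear size therefore suffices for up to $n^{2/3}$ pairs, and the exponent $2/3$ is optimal.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the time needed to construct \emph{shortcut sets}. A shortcut set makes a directed graph shallow without changing its reachability relation, and it is the main tool behind parallel and streaming algorithms for reachability \cite{UY91,Fin18,JLS19,HLMT26}. Throughout, graphs have $n$ nodes and $m=\Omega(n)$ edges.

\begin{definition}[Shortcut sets]
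A \textbf{shortcut set} of a directed graph $G$ is a set $H$ of pairs $(u,v)$ such that $u$ reaches $v$ in $G$. It has \textbf{hopbound} $\beta$ if, whenever $u$ reaches $v$, some $u\leadsto v$ path in $G\cup H$ has at most $\beta$ edges.
\end{definition}

Two questions about shortcut sets of size $\Oish(n)$ have been pursued side by side.
\begin{itemize}
\item \emph{What hopbound exists?} Kogan and Parter \cite{KP22} improved the folklore $\sqrt n$ to $n^{1/3}$, and Bals, Blikstad, Bodwin, Dadush, Forster, and Nazari \cite{BBB25} showed that a greedy algorithm matches this. The best lower bound is about $n^{1/4}$ \cite{BH23,VXX24}.
\item \emph{What hopbound can be computed in almost-linear time?} This is the question that matters for single-source reachability, where a slower construction already costs more than a sequential search. Here the answer has remained $\sqrt n$; see Table~\ref{tbl}.
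\end{itemize}

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
\textbf{Hopbound} & \textbf{Time} & \textbf{Citation}\\
\midrule
$\Oish(n^{2/3})$ & $\Oish(m)$ & \cite{Fin18}\\
$n^{1/2+o(1)}$ & $\Oish(m)$ & \cite{JLS19}\\
$O(n^{1/2})$ & $m^{1+o(1)}$ & \cite{KP23,BDH26}\\
$\Oish(n^{1/3})$ & $\Oish(mn^{1/3})$ & \cite{KP23}\\
$O(n^{1/3})$ & $\Oish(mn^{2/3})$, deterministic & \cite{BDH26}\\
\midrule
$O(n^{1/3+\eps})$ & $O(mn^{\eps})$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{\label{tbl}Constructions of shortcut sets of size $\Oish(n)$.}
\end{table}

\subsection{Certified Shortcuts and the Square-Root Barrier}

Haeupler, Roeyskoe, and Zhang \cite{HRZ26} gave a structural explanation for this gap. They call $H$ \emph{certified} if each $(u,v)\in H$ has a node $w$ with $(u,w),(w,v)\in G\cup H$. They show that the known fast constructions extend to certified sets of near-linear size, and that the constructions of \cite{KP22} and \cite{BBB25} do not. They also show that certified sets of size $\Oish(n)$ can need hopbound $\widetilde\Omega(n^{1/3})$.

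The exponent $1/2$ in \cite{JLS19} comes from a recursion which, roughly, cuts a path into $K$ pieces lying in subproblems of size $n/K^2$. To reach $1/3$ we need subproblems of size $n/K^3$. This is a statement about dimension: if many families of hard paths cross one another, then the graph should look at least three-dimensional.

Three families are not enough. Gowers and Long \cite{GL21} construct $n\ge q^{1.546}$ triples in $[q]^3$ such that any two which agree in one coordinate are strictly ordered in the other two. Fixing a coordinate gives a path that is the only route between its ends. Each triple is on three such paths, and their average length is $\Omega(n^{0.35})$. So the algorithm must separate the families when there are few of them, and the analysis must exploit their number when there are many.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a randomized algorithm that, given a directed graph, runs in time $O(mn^\eps)$ and with high probability returns a shortcut set of size $O(n)$ and hopbound $O(n^{1/3+\eps})$.
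\end{theorem}

Every edge considered by the algorithm joins the root of a search tree to a node of that tree. This has two structural consequences.

\begin{theorem}\label{thm:cert}
For every $\eps>0$, every DAG has a certified shortcut set of size $O(n^{1+\eps})$ and hopbound $O(n^{1/3+\eps})$.
\end{theorem}

A \emph{reachability preserver} for a set of demand pairs is a subgraph in which every reachable demand pair stays reachable.

\begin{theorem}\label{thm:pres}
For every $\eps>0$, any $p$ demand pairs in a directed graph have a reachability preserver with $O(n^{1+\eps}+pn^{1/3+\eps})$ edges.
\end{theorem}

The upper bounds of \cite{AB18,BHT23} are almost linear only up to $p=n^{1/2}$. Abboud and Bodwin \cite{AB18} show that $\Omega(n^{2/3}p^{1/2})$ edges can be necessary, so the threshold $n^{2/3}$ in Theorem~\ref{thm:pres} has the right exponent. Their bound also shows that $1/3$ cannot be lowered in Theorem~\ref{thm:cert}. Indeed, a certified set $H$ of hopbound $\beta$ in a DAG unfolds into a preserver with at most $2|H|+p\beta$ edges.

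These results do not narrow the existential gap between $n^{1/4}$ and $n^{1/3}$. The algorithm is sequential, and the proof gives no explicit bound on the constants that depend on $\eps$.

Section~\ref{sec:alg} derives all three theorems from one Partition Lemma about posets. That lemma is proved in Sections~\ref{sec:part} and~\ref{sec:ent}.

\subsection{Other Related Work}

Ashvinkumar, Bernstein, Probst Gutenberg, and Saranurak \cite{ABPS26} go below $\sqrt n$ in near-linear work on non-sparse graphs, using more than $\Oish(n)$ shortcut edges. Hoppenworth, Li, Mahabadi, and Tarnawski \cite{HLMT26} obtain $n^{1/3+o(1)}$ passes for semi-streaming reachability by storing a large shortcut set implicitly. Neither improves the almost-linear-time hopbound for sparse graphs.

Several ingredients below are borrowed. Carving by random pivots is due to Fineman \cite{Fin18}, and partitioning by pivot signatures to Jambulapati, Liu, and Sidford \cite{JLS19}. Lemma~\ref{lem:chain} uses the proof of Mirsky's theorem \cite{Mir71}. Studying a counterexample with the extremal exponent is a standard strategy for Kakeya-type problems, as in \cite{WZ22}. The scale-by-scale argument of Section~\ref{sec:ent} is in the spirit of Guth's proof of the multilinear Kakeya inequality \cite{Gut15} and of local entropy averages \cite{HS12}.

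\section{Warmup: Random Pivots Isolate Thin Chains}\label{sec:warm}

A \emph{space} is a finite poset $V$ with a probability measure $\mu$. A DAG is a space under reachability and the uniform measure. The words ``above'' and ``below'' include equality. A set is \emph{convex} if it contains everything between any two of its elements. A chain is \emph{$\theta$-thin} if the elements of $V$ between its two ends have measure at most $\theta$. A path that is not thin can be shortcut through a random node, so the thin ones are the difficulty.

\begin{definition}[Gradings]
A \textbf{grading} of \textbf{height} $L$ is a partition of $V$ into \textbf{cells}, each with a \textbf{rank} in $\{0,\dots,L-1\}$, such that whenever $u<v$ lie in different cells, the cell of $u$ has smaller rank. Heights are powers of two, and ranks are written as bit strings.
\end{definition}

Cells are convex, and two comparable elements share a cell exactly when they share a rank. The \emph{quotient} by a grading is the space of its cells, ordered by the transitive closure of the relations between their elements. Any coarser grading is also a grading of this quotient. Splitting off an up-set or a down-set gives a grading of height $2$, and every convex set is a cell of a grading of height $4$. We use three operations.
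\begin{itemize}
\item \emph{Concatenation.} If each cell of a grading of height $L$ has its own grading of height $L'$, concatenating ranks gives a grading of height $LL'$.
\item \emph{Join.} The common refinement of gradings of heights $L_i$ is a grading of height at most $2\sum L_i$, by adding ranks.
\item \emph{Merging.} For $0<x\le1$, every grading has a coarsening of height $O(1/x)$ in which each old cell of measure at most $x$ lies in a cell of measure at most $2x$. To obtain it, list the cells by rank and greedily merge consecutive cells of measure at most $x$.
\end{itemize}

\subsection{Carving}

To \emph{carve} a convex set $S$, draw $z_1,z_2,\dots$ independently from $\mu$. If $z_j$ is still in $S$ at step $j$, remove from $S$ the elements above $z_j$ as one cell and those strictly below $z_j$ as another. After any number of steps, the removed cells and the remainder form a grading of $S$. Let $\sigma_j$ be the measure removed at step $j$, and let $\den(S)=(\mu\times\mu)\{(u,v)\in S^2:u\le v\}$.

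\begin{lemma}\label{lem:carve}
Step $j$ removes an element of a fixed chain $P$ with probability at most $4/j$. Moreover, $\E\sigma_j\le2\den(S)$ and $\Pr[\sigma_j\ge x]\le(1-x)^{j-1}$ for $0<x\le 1$.
\end{lemma}
\begin{proof}
Before step $j$, consider the remaining elements that are below a remaining element of $P$, and let $\alpha_j$ be their measure. Sort them by the first remaining element of $P$ above them. If $z_j$ is one of them, only those strictly earlier in this order count towards $\alpha_{j+1}$. So the conditional expectation of $\alpha_{j+1}$ is at most $\alpha_j-\alpha_j^2/2$, and Jensen's inequality gives $\E\alpha_j\le2/j$ by induction. The elements above $P$ are symmetric, which proves the first claim.

The bound on $\E\sigma_j$ is immediate. For the tail bound, fix $z_j$. If $\sigma_j\ge x$, then at every earlier step the remaining elements comparable to $z_j$ had measure at least $x$, and that step missed them.
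\end{proof}

\subsection{Isolating a Thin Chain}

Draw $k$ \emph{pivots} from $\mu$. The \emph{signature} of an element records which pivots are above it and which are below it. The signature classes form a grading, and a chain meets at most $2k+1$ of them. A class is \emph{large} if its measure exceeds $k^{-5}$. For an ordered pair $(S,S')$ of large classes, define an up-set and a down-set by
\[
U=\{v:\text{every pivot above $v$ is above $S$}\},\qquad
D=\{v:\text{every pivot below $v$ is below $S'$}\}.
\]
Draw $\lceil\sqrt k\rceil$ fresh pivots. Let $U^+$ consist of the elements above a fresh pivot in $U$, and $D^-$ of the elements below a fresh pivot in $D$. The grading $\Pi(S,S')$ is obtained by partitioning $V$ according to membership in $U,D,U^+,D^-$ and carving each part.

The \emph{core} of a chain runs from its first to its last element in a large class. It may be empty.

\begin{lemma}\label{lem:isolate}
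Let $P$ be a $(1/k)$-thin chain. With probability $1-O(k^{-1/8})$, if its core starts in $S$ and ends in $S'$, then every carved cell of $\Pi(S,S')$ that meets the core has measure at most $k^{-1/8}$.
\end{lemma}
\begin{proof}
Let $x(v)$ be the measure of the elements that are above $v$ but not above $\min P$. If $v\in U$, none of these is one of the first $k$ pivots. Hence $\E\sum_{v\in U}\mu(v)x(v)\le\max_x x(1-x)^k\le1/k$. The elements of $U^+$ not above $\min P$ therefore have expected measure $O(k^{-1/2})$. The same holds for the elements of $D^-$ not below $\max P$, so by thinness $\E\mu(U^+\cap D^-)=O(k^{-1/2})$.

If $v\in U\setminus U^+$, the fresh pivots miss all elements of $U$ below $v$. The same estimate gives $\E\den(U\setminus U^+)=O(k^{-1/2})$, and likewise for $D\setminus D^-$. The core lies in $U\cap D$, and we have shown that each part inside $U\cap D$ has $\E\den=O(k^{-1/2})$. Now apply Lemma~\ref{lem:carve}, using Markov's inequality for the steps $j\le k^{1/4}$ and the tail bound for the rest.
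\end{proof}

This lemma finds small cells while hardly cutting the chain, but only if we guess the right one of up to $k^{10}$ pairs. The remaining work is to make the number of guesses negligible.

\section{Recursive Partitioning Achieves the Cube-Root Hopbound}\label{sec:alg}

\subsection{Partition Lemma and Proof of Theorem~\ref{thm:main}}

Let $K$ be a large parameter, and fix functions $\theta=K^{-\omega(1)}$ and $\nu=\exp(-K^{o(1)})$ of $K$ with $\nu\le1/K$. A chain is \emph{admissible} if it is $\theta$-thin and each of its elements has measure at least $\nu$.

\begin{lemma}[Partition Lemma]\label{lem:part}
For every $\eps>0$, all such $\theta,\nu$, and all sufficiently large $K$, every space has a list of at most $K^\eps$ gradings with the following property. Each admissible chain splits into at most $K^{1+\eps}$ consecutive parts, each contained in a cell of measure at most $K^{-3+\eps}$ of some grading in the list.
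\end{lemma}

We first deduce Theorem~\ref{thm:main} for DAGs. Assume $\eps\le1/10$, let $K$ be a sufficiently large integer constant, and put
\[
k=K^{\lceil\log K\rceil},\qquad R=\lceil k^{30/\eps}\rceil,\qquad\theta=k^{-1/8},\qquad\nu=R^{-9}.
\]

\paragraph{The algorithm.} A call receives a convex set $V$ of nodes, with the uniform measure. By convexity, $G[V]$ has the same reachability relation on $V$ as $G$. If $|V|\le K$ the call stops. Otherwise it does the following.
\begin{enumerate}[label=(\arabic*)]
\item Draw $k^2$ random \emph{hubs}. For each hub $z$, add a shortcut edge between $z$ and every node of $V$ comparable to it, in the direction of reachability.
\item Compute the signature classes and all gradings $\Pi(S,S')$, carving until nothing remains. Cells carved in the first $R$ steps are \emph{early}, and the others are \emph{late}.
\item Join the gradings $\Pi(S,S')$ as they stood after $R$ steps, and call the resulting cells \emph{atoms}. Find the list of Lemma~\ref{lem:part} for the quotient by exhaustive search.
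\item Recurse on (i) $K$ nearly equal blocks of a topological order, (ii) the signature classes that are not large, (iii) the late cells of measure at most $R^{-1/2}$, (iv) the atoms of measure less than $\nu$, and (v) the cells of measure at most $K^{-3+\eps}$ in the list.
\end{enumerate}

\paragraph{Running time.} The number of atoms is bounded in terms of $K$, so the exhaustive search takes constant time. After step $R$ of a carving we draw only among the remaining nodes, and we charge each search to the edges at the nodes it removes. A call thus takes time linear in the size of $G[V]$. For any node $v$, the recursive calls $S$ containing it satisfy
\[
\sum_{S\ni v}\mu(S)^\eps\le(2/K)^\eps+k^{-5\eps}+k^{10}R^{-\eps/2}+\nu^\eps+K^{\eps-(3-\eps)\eps}\le\tfrac12 .
\]
By induction, each node is in at most $2n^\eps$ calls. So the total time is $O(mn^\eps)$.

\paragraph{Hopbound.} For a chain $P$, let $f(P)$ be the least number of consecutive parts into which it splits so that each part is a single node or has its ends connected by two shortcut edges through a hub.

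\begin{lemma}\label{lem:hops}
For a fixed chain $P$ in a call on $V$, we have $\E f(P)\le K|V|^{1/3+\eps}$.
\end{lemma}
\begin{proof}
We use induction, the case $|V|\le K$ being trivial. Give weight $\mu(S)^{1/3+\eps}$ to a part of $P$ that we pass to a recursive call $S$. It is enough to show that either a hub of this call lies between the ends of $P$, or $P$ splits into such parts, and that the expected total weight is at most $1/2$. The calls of type (i) always give a split of weight at most $K$. We use them on the failure events below, whose total probability is $O(k^{-1/8})$.

If $P$ is not $(1/k)$-thin, a hub lies between its ends except with probability $e^{-k}$. So let $P$ be thin. Its nodes outside the core go to calls of type (ii), with weight at most $(2k+1)k^{-5/3}$. For the core, take the grading in Lemma~\ref{lem:isolate}. Outside a failure event, the conclusion of that lemma holds and $\sigma_j\le j^{-1/2}$ for all $j>R$. By Lemma~\ref{lem:carve}, the parts in late cells then have expected weight $\sum_{j>R}O(j^{-7/6})=O(R^{-1/6})$.

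The same lemma shows that the core meets $O(\log R)$ early cells in expectation. Within one such cell, the visited atoms of measure at least $\nu$ form an admissible chain in the quotient, because the cell is convex there and has measure at most $\theta$. Lemma~\ref{lem:part} covers the nodes of $P$ in these atoms by parts of type (v), of total weight at most $K^{1+\eps-(3-\eps)(1/3+\eps)}\le K^{-\eps}$. All other nodes of the core lie in atoms of type (iv). A chain meets $O(k^{10}R)$ atoms, so these contribute $O(k^{10}R\nu^{1/3})=O(1/R)$.

Since $\log R=O(\eps^{-1}\log^2K)$, every contribution tends to zero as $K$ grows.
\end{proof}

Fix one path for each reachable pair. Sample each node into a set $V'$ with probability $n^{-2\eps}$, and apply Lemma~\ref{lem:hops} to the chain of sampled nodes on each fixed path. After $O(\log n)$ independent runs, with high probability all these chains have $f=O(n^{1/3+\eps})$. Keep only the shortcut edges between a hub and a node of $V'$. With high probability there are $O(|V'|n^\eps\log n)=O(n)$ of them, and every unsampled stretch of a fixed path has $O(n^{2\eps}\log n)$ nodes. The hopbound is therefore $O(n^{1/3+3\eps}\log n)$. Rescaling $\eps$ proves Theorem~\ref{thm:main} for DAGs.

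\subsection{Proofs of Theorems~\ref{thm:cert} and~\ref{thm:pres}}

Keep all $O(n^{1+\eps}\log n)$ edges from $O(\log n)$ runs, and apply Lemma~\ref{lem:hops} to the fixed paths themselves. The hopbound is $O(n^{1/3+\eps})$. An edge between a hub $z$ and a node $v$ is either already in $G$, in which case we drop it, or is certified by the parent of $v$ in the search tree of $z$. This proves Theorem~\ref{thm:cert}. For Theorem~\ref{thm:pres}, take the union of these search trees, and add for each demand pair the $O(n^{1/3+\eps})$ edges between consecutive parts of its path.

\subsection{Reducing to DAGs}

Contract the strongly connected components. For Theorem~\ref{thm:main}, add a bidirected star in each component, which costs $O(n)$ edges and a constant factor in the hopbound. For Theorem~\ref{thm:pres}, keep an in-tree and an out-tree with a common root in each component.

\section{Thin Chains Cross Few Cells}\label{sec:part}

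We now prove the Partition Lemma. We define its best exponent, suppose this is less than $3$, and take an extremal instance. In that instance we find two paths through a common cell, each of which crosses the other's grading much faster than its own. We also find a third chain along which the ranks of these gradings grow almost linearly. This linearity is the extra information needed to rule out examples like that of Gowers and Long, and we obtain it by charging gradings slightly for their height. The three directions then force exponent $3$.

\subsection{Exponent Lemma and Proof of Lemma~\ref{lem:part}}

Fix $0<\lambda\le1/5$ and write $\lg=\log_K$. The \emph{score} of a cell $S$ in a grading of height $L$ is
\[
-\lg\mu(S)-\lambda\lg L .
\]

\begin{definition}[Achievable pairs]
A pair $(\rho,\gamma)$ is \textbf{achievable} if, for all $\theta,\nu$ as above, every space has a list of $K^{\rho+o(1)}$ gradings such that each admissible chain splits into $K^{1+o(1)}$ consecutive parts, each inside a cell of score at least $\gamma-o(1)$ of some grading in the list. The $o(1)$ terms are uniform over spaces. Let $e(\rho)$ be the supremum of such $\gamma$.
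\end{definition}

\begin{lemma}[Exponent Lemma]\label{lem:exp}
If $\lambda$ is sufficiently small, then $e(\rho)\ge3-\lambda$ for every $\rho>0$.
\end{lemma}

Lemma~\ref{lem:part} follows by taking $\lambda,\rho<\eps$. The rest of the paper proves Lemma~\ref{lem:exp}.

Clearly $e$ is nonnegative and nondecreasing, and a diagonal argument shows that a finite supremum is attained. By merging, we may assume that all heights in a list are at most $K^{\gamma/(1-\lambda)+o(1)}$. Replacing $K$ by $K^t$ gives a list \emph{at scale $t$}, with $K^{\rho t+o(1)}$ gradings, $K^{t+o(1)}$ parts, and score $\gamma t-o(1)$.

Lists can be \emph{composed}. Given a grading, take a second list inside each cell, with the normalized measure. For each index $i$ and each of the $O(\log K)$ possible heights $L'$, form a concatenation that uses the $i$th grading of a cell if it has height $L'$, and leaves the cell whole otherwise. Scores add under concatenation. Cells of measure below a large constant power of $1/K$ are always left whole, since their score is already high enough. In the other cells, normalizing changes $\theta$ by a polynomial factor, which the definition allows. Composing scales $t$ and $1-t$ shows that $e$ is concave.

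\paragraph{Paths, pieces and costs.} From now on a \emph{path} is a nondecreasing step function $P:[0,1)\to V$. It is admissible if its image is. A \emph{position} is a pair $(P,u)$ with $u\in[0,1)$, and its cell is the cell of $P(u)$. A random path, always with finite support, gives a random position by choosing $u$ uniformly. A grading, or any monotone function, cuts $[0,1)$ into maximal intervals on which it is constant along $P$. We call these \emph{pieces}. Its \emph{cost} at $(P,u)$ is $-\lg$ of the length of the piece containing $u$. Two counting facts will be used often.
\begin{enumerate}[label=(F\arabic*)]
\item If a subset of $[0,1)$ is covered by $K^x$ pieces, its points of cost more than $x+y$ have measure at most $K^{-y}$.
\item If a subset of $[0,1)$ is covered by $N_i$ pieces of the $i$th grading for each $i$, it is covered by $\sum N_i$ pieces of their join.
\end{enumerate}

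\begin{lemma}\label{lem:dual}
Suppose that for all $\theta,\nu$, every space, and every random admissible path, some grading has cost at most $1+o(1)$ and score at least $\gamma-o(1)$ with probability at least $p=K^{-\rho-o(1)}$, uniformly. Then $(\rho,\gamma)$ is achievable.
\end{lemma}
\begin{proof}
Choose an integer $q=K^{1+o(1)}$ with $\lg q$ larger than the cost bound. Consider the constant admissible paths, and the paths that spend time $1/q$ on each element of an admissible $q$-element chain. By the minimax theorem, one random grading succeeds on each of these with probability at least $p$. Call two elements \emph{linked} if, with probability at least $p/2$, they share a cell of the required score. Each element of an admissible chain is linked to itself. Each admissible $q$-element chain has a linked consecutive pair, since a successful element shares its cell with a neighbor.

Split an admissible chain greedily into maximal parts with linked ends. The first elements of consecutive parts are not linked, so there are fewer than $q$ parts. At most $\nu^{-2}$ pairs are relevant, so $O(p^{-1}\log(1/\nu))$ samples of the grading suffice for all linked pairs.
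\end{proof}

\begin{lemma}\label{lem:base}
$e(400)\ge4$.
\end{lemma}
\begin{proof}
Use Section~\ref{sec:warm} with $k=\lceil K\rceil$. Toss a coin, and output either the signature classes or $\Pi(S,S')$ for a random pair of large classes, carved for $\lceil\nu^{-3}\rceil$ steps. The carving removes every element of an admissible path with probability $1-o(1)$, and by Lemma~\ref{lem:carve} it makes $K^{o(1)}$ pieces in expectation. By Lemma~\ref{lem:isolate} and (F1), with probability $\Omega(K^{-10})$ a random position has one of two outcomes: cost $1+o(1)$ or less and cell measure at most $K^{-5}$, or cost $o(1)$ and cell measure at most $K^{-1/8}$.

Repeat inside each cell of measure more than $K^{-5}$, for $40$ rounds in all. With probability $\Omega(K^{-400})$, the final cost is at most $1+o(1)$ and the final measure is at most $K^{-5}$. Merging with $x=K^{-5}$ gives score at least $5(1-\lambda)-o(1)$. Apply Lemma~\ref{lem:dual}.
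\end{proof}

\subsection{An Extremal Instance}

Suppose for contradiction that $e(\bar\rho)=3-\lambda-\zeta$ with $\bar\rho,\zeta>0$. By concavity and Lemma~\ref{lem:base}, $e'\ge1/400$ wherever it exists in $(0,\bar\rho]$. Concavity also gives $\rho e'(\rho)\le e(\rho)-e(0^+)$, which tends to $0$ with $\rho$. Choose a point of differentiability $\rho_*$ that minimizes $\rho e'(\rho)$ up to a factor $2$ on $[x,\bar\rho]$, where $x$ is tiny. Put
\[
a=\rho_*e'(\rho_*),\qquad\gamma=e(\rho_*)-a .
\]
We can make $a$ as small as we like. We have $\rho_*\le400a$ and $0\le\gamma\le3-\lambda-\zeta$. Integrating $e'(\rho)\ge a/(2\rho)$ gives
\begin{equation}\label{eq:growth}
e(M\rho_*)\ge\gamma+\tfrac a2\ln M\qquad(1\le M\le\bar\rho/\rho_*).
\end{equation}
Below, $C$ denotes a numerical constant that may change from line to line but depends on no parameter.

\begin{lemma}[Extremal instance]\label{lem:hard}
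For some $\theta,\nu$ and arbitrarily large $K$, there are a space and a random admissible path with the following property. Let $0\le t\le2$ and $1\le M\le1/\rho_*$. Let $E$ be a set of positions of probability at least $K^{-M\rho_*}$, covered on every path by $K^t$ pieces of a grading $Z$. Then some position in $E$ has score less than $\gamma t+CMa$ in $Z$.
\end{lemma}
\begin{proof}
Otherwise, for all $\theta,\nu$ and all large $K$, every instance has a violation $(t,M,E,Z)$. By merging we may assume $Z$ has polynomial height. Put $M'=\lceil M\rceil$, and round $t+2M\rho_*$ up to a multiple $t'$ of $\rho_*$. By (F1), half of $E$ has cost at most $t'$. If $C$ is large enough, all of $E$ has score at least $\gamma t'+(M'+1)a$.

Let $q$ be a large constant and $\rho'=\rho_*(q-M')/(q-t')$. There are finitely many possible pairs $(t',M')$, and for each of them differentiability at $\rho_*$ gives
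\[
(q-t')e(\rho')\ge(q-t')\gamma+(q-M')a-a/2 .
\]
Compose $Z$ with lists for $(\rho',e(\rho'))$ at scale $q-t'$, and pick a random member of the result. Apply (F1) inside each piece of $Z$. With probability at least $K^{-q\rho_*-o(1)}$, the cost is at most $q+o(1)$ and the score is at least $qe(\rho_*)+a/2-o(1)$. Lemma~\ref{lem:dual}, with $K^q$ in place of $K$, now contradicts the definition of $e(\rho_*)$.
\end{proof}

We work in this instance from now on, and choose the parameters in the following order. First, $M_0$ is large compared with the constants $C$, and $M_j=\exp(M_{j-1}^3)$ for $j=1,2$. Next, $1/s$ is an integer that is large compared with $M_2$. In the rest of this section, $O(\cdot)$ and $\Omega(\cdot)$ hide constants depending only on $M_0,M_1,M_2,s$, and $\lambda$ is small compared with those constants. Then $a$ is sufficiently small in terms of $\lambda,\zeta,\bar\rho$, and $T\ge100/a$ is a multiple of $1/s$. The multiples of $1/T$ in $[0,1]$ are \emph{grid points}. Finally $K\to\infty$, and \emph{whp} means with failure probability $(\log K)^{-\omega(1)}$.

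\subsection{Towers of Gradings}

For each \emph{level} $j\in\{0,1,2\}$, put $\rho_j=M_j\rho_*$ and compose $T$ rounds of lists for $(\rho_j,e(\rho_j))$ at scale $1/T$. This gives $K^{\rho_j+o(1)}$ \emph{towers}. A tower $w$ is a sequence of successively finer gradings $Z^w_t$, one for each grid point $t$. The rank in each is a prefix of the rank in the next, and each round multiplies the height by at most $K^{4/T}$. We write $w[r]$ for the first $\lfloor r\log_2K\rfloor$ bits of the final rank, and call it the prefix of \emph{length} $r$.

The composition splits each path into nested parts. So we can assign to each position a level-$j$ tower $W_j$ such that, by (F1), whp for all grid points $t$,
\begin{equation}\label{eq:own}
Z^{W_j}_t\text{ has cost at most }t+o(1)\text{ and score at least }e(\rho_j)t-o(1).
\end{equation}
Condition on the most likely values of the heights $K^{h_j(t)}$ of these gradings and, up to a factor $2$, the measures $K^{-g_j(t)}$ of the position's cells. Lemma~\ref{lem:hard} shows that these measures are whp at least $K^{-C}$, so this event has probability at least an inverse power of $\log K$. All later probabilities are conditional on it. This affects neither whp statements nor the use of Lemma~\ref{lem:hard}, apart from its constant. Discard the towers with other heights.

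For $j\in\{1,2\}$, a cell $S$ of a level-$j$ tower and a cell $S_0$ of a level-$0$ tower, at the same grid point, are \emph{close} if
\[
\mu(S\cap S_0)\ge K^{-C_0M_ja}\max\{\mu(S),\mu(S_0)\},
\]
where $C_0$ is a large numerical constant. We ignore cells of measure zero. A cell is close to at most $K^{C_0M_ja}$ cells of any one grading.

\begin{lemma}\label{lem:typ}
Whp a position satisfies the following for $j\in\{1,2\}$ and all grid points $t$.
\begin{enumerate}[label=(\alph*)]
\item Its cells in $Z_t^{W_j}$ and $Z_t^{W_0}$ are close.
\item For every level-$j$ tower $w$, if its cells in $Z^w_t$ and $Z_t^{W_0}$ are close, then $Z^w_t$ has cost at most $t+CM_ja$.
\item For every level-$1$ tower $w$ and all $r\le r'$, the costs of $w[r]$ and $w[r']$ differ by at most $r'-r+CM_1a$.
\end{enumerate}
Moreover, for all $i,j\in\{0,1,2\}$,
\begin{equation}\label{eq:type}
g_i(t)=\gamma t+\lambda h_j(t)\pm O(a).
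\end{equation}
\end{lemma}
\begin{proof}
Suppose (a) fails with probability $K^{-\rho_*}$, and fix the most likely pair of towers on this event. Refine the grading with the larger cell by the other one, merging inside each cell at relative measure $2K^{-C_0M_ja}$. The score becomes at least $\gamma t+(1-\lambda)C_0M_ja-o(1)$. By \eqref{eq:own} and (F2), $K^{t+o(1)}$ pieces suffice. This contradicts Lemma~\ref{lem:hard} with $M=4M_j$ when $C_0$ is large.

For (b), fix the path, $W_0$ and $w$. The positions satisfying \eqref{eq:own} lie in $K^{t+o(1)}$ level-$0$ cells, each close to at most $K^{C_0M_ja}$ cells of $Z^w_t$. Apply (F1) and a union bound over the pairs of towers. For (c), apply (F1) inside each piece of $w[r]$ and take a union bound over $w$ and the two prefixes.

Finally, \eqref{eq:own} and Lemma~\ref{lem:hard} give \eqref{eq:type} for $i=j$, and (a) gives $g_i=g_j\pm O(a)$.
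\end{proof}

A position is \emph{typical} if it satisfies \eqref{eq:own} and (a)--(c). Note that \eqref{eq:type} implies $h_1(t)=h_2(t)\pm O(a/\lambda)$.

\subsection{One Path's Tower Is Expensive for Another}

For a multiple $t$ of $s$, the \emph{profile} $Y_t$ of a position records $W_0$ and the following data for each multiple $t'\le t$ of $s$: its cell in $Z^{W_0}_{t'}$, and every pair $(w,S)$ such that $w$ has level $1$ or $2$, $S$ is its cell in $Z^w_{t'}$, and $S$ is close to that level-$0$ cell. Once $W_0$ is fixed, $Y_t$ is a function on $V$. We first show that a grading can determine the profile at almost no cost in height.

\begin{lemma}\label{lem:profile}
Fix $j\in\{1,2\}$, a value of $W_0$, and a multiple $t\le1$ of $s$. There is a grading $X_t$ of height at most $K^{h_j(t)+O(a)}$ such that the typical positions with this $W_0$ lie in cells where $Y_t$ is constant, and are covered on every path by $K^{t+4s}$ pieces.
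\end{lemma}
\begin{proof}
Let $X_0$ be trivial. To build $X_{t+s}$, we refine each cell of $X_t$ on which $Y_t$ is constant, in two stages.

The cell lies within a single cell of $Z^w_t$ for each level-$j$ tower $w$ that its profile records at $t$. First join the gradings $Z^w_{t+s}$ of these towers, using only their new rank bits. This multiplies the height by $K^{h_j(t+s)-h_j(t)+O(a)}$.

Each resulting cell lies in one cell of each of these $Z^w_{t+s}$. List the cells of $Z^{W_0}_{t+s}$ close to one of those, and then all cells of levels $1$ and $2$ close to a listed cell. The list has $K^{O(a)}$ convex sets, so refining by membership in all of them multiplies the height by $K^{O(a)}$. By Lemma~\ref{lem:typ}(a), the level-$0$ cell of a typical position is listed. Hence $Y_{t+s}$ is constant on its new cell.

On a fixed path, let $N_t$ count the pieces of $X_t$ containing the typical positions in question. They lie within $K^{t+o(1)}$ pieces of $Z^{W_0}_t$. Each of the latter has $K^{O(a)}$ close cells, and each close cell contributes at most $K^{4s}$ new boundaries in the first stage. So $N_{t+s}\le K^{O(a)}(N_t+K^{t+4s})$, which gives $N_t\le K^{t+3s+O(a)}$.
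\end{proof}

In base $K$, the entropy $\Ent(W_1,W_2\mid Y_t)$ is nonincreasing in $t$ and at most $3\rho_2$. So there are multiples $t_0\ge1/2$ and $t_1=t_0+10s\le1$ of $s$ between which it drops by at most $CsM_2\rho_*$. Let $W_{<1}$ be empty and $W_{<2}=W_1$. Call a position \emph{stable} if, for $j=1,2$, its own values satisfy
\[
\Pr[W_j\mid W_{<j},Y_{t_1}]\le K^{\rho_*}\Pr[W_j\mid W_{<j},Y_{t_0}].
\]
By the chain rule, the logarithm of each ratio has expectation at most $CsM_2\rho_*$. It is below $-x$ with probability at most $K^{-x}$. Since $s$ is small, Markov's inequality shows that a position is stable with probability at least $0.99$.

\begin{lemma}[Separation]\label{lem:sep}
Let $j\in\{1,2\}$ and $\kappa_j=M_{j-1}^2a$. Draw two positions independently given a common random value of $(W_{<j},Y_{t_1})$, and let $w$ be the level-$j$ tower of the first. Whp, if the first is stable, then for every grid point $t\in[t_0+4s,t_1]$ the prefix $w[h_j(t)-a]$ has cost more than $t+\kappa_j$ at the second.
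\end{lemma}
\begin{proof}
Fix $t$, and suppose that with probability at least $K^{-\rho_*}$ both positions are typical and the claim fails. Call a level-$j$ tower $w$ \emph{cheap} for a typical position if the profile records $w$ at $t_0$, the score in $Z^w_t$ is at least $e(\rho_j)t-o(1)$, and $w[h_j(t)-a]$ has cost at most $t+\kappa_j$. (A prefix of negative length is empty.) On the failure event, the first position's tower is cheap for the second, since equal profiles put them in the same cells of that tower.

By stability, a tower drawn from the law of $W_j$ given only $(W_{<j},Y_{t_0})$ is cheap with probability at least $K^{-2\rho_*}$. By averaging, the same holds for a tower that is a fixed function of $(W_{<j},Y_{t_0})$. Fixing the best $W_0$ and $W_{<j}$ leaves a set $E$ of typical positions, of probability at least $K^{-CM_{j-1}\rho_*}$, for which $Y_{t_0}$ selects a cheap tower.

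Take $X_{t_0}$ from Lemma~\ref{lem:profile}. In each cell whose profile is constant and records the selected tower $w$ at $t_0$, concatenate with $Z^w_t$, using its rank bits after $t_0$. Positions in $E$ get score at least $e(\rho_j)t-O(\lambda a)\ge e(\rho_j)t-a$. Within a piece of $X_{t_0}$ of length $l$, they lie in at most $2+lK^{t+\kappa_j}$ pieces of the prefix, and each of these splits into at most $2K^a$ pieces. So $6K^{t+\kappa_j+a}$ pieces cover $E$ on any path. Lemma~\ref{lem:hard} and \eqref{eq:growth} give
\[
\tfrac a4M_{j-1}^3\le(e(\rho_j)-\gamma)t\le3M_{j-1}^2a+CM_{j-1}a,
\]
which is false because $M_0$ is large.
\end{proof}

\subsection{Four Paths and a Long Chain}

Draw a profile $Y_{t_1}$. Given it, draw two independent values $\pi,\tau$ of $W_1$. Draw two independent positions given the profile and $W_1=\pi$, on paths $P_1,P_2$, and two more given the profile and $W_1=\tau$, on paths $P_3,P_4$. Let $x_i$ be the level-$2$ tower of the $i$th position. Let $J_t$ be the join at $t$ of the six towers $\pi,\tau,x_1,\dots,x_4$.

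With probability at least $0.9$, all four positions are typical and stable, and Lemma~\ref{lem:sep} holds with $j=2$ within each pair and with $j=1$ across the pairs. The positions then share a cell of $J_t$ for every grid point $t\le t_1$. By Lemma~\ref{lem:typ}(b), each of the six gradings has cost at most $t+O(a)$ at each position.

We may also assume that the shared cell of $J_t$ has measure at least $K^{-g_0(t)-O(a)}$. If this failed with probability $K^{-\rho_*}$, we could fix the six towers and contradict Lemma~\ref{lem:hard}, using (F2) and \eqref{eq:type}. Condition on all these events and on the most likely six towers. The conditioning has probability at least $K^{-O(\rho_*)}$.

For $t\in[t_0+4s,t_1]$, the cost of $Z^\tau_t$ on $P_1$ and $P_2$ lies between $t+\kappa_1$ and $t+CM_1a$. So Lemma~\ref{lem:typ}(c) gives
\begin{equation}\label{eq:h}
h_1(t')-h_1(t)\ge t'-t-CM_1a\qquad(t_0+4s\le t\le t'\le t_1).
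\end{equation}

\begin{lemma}\label{lem:chain}
There is a power of two $L=K^{h_1(t_1)-O(a/\lambda)}$ with the following property. After conditioning on an event of probability $\Omega(1/\log K)$, the shared cell lies on a random $L$-element chain $A$ in the quotient by $J_{t_1}$, and given $A$ it is uniform on $A$ up to a factor $2$. Along $A$, each rank value of each of the six gradings at $t_1$ occurs at most $K^{O(a)}$ times.
\end{lemma}
\begin{proof}
The shared cell has $K^{O(1)}$ possible values. Choose a set of them with total probability $\Omega(1/\log K)$ and with probabilities equal up to a factor $2$. Remove disjoint $L$-element chains from this set for as long as possible. If half the cells are removed, condition on the shared cell being one of them, and let $A$ be its chain.

Otherwise, half the cells remain and contain no such chain. For $v\in V$, let $i(v)$ be the size of the longest chain of remaining cells below the cell of $v$. Give $v$ rank $2i(v)-1$ if it is in a remaining cell, and rank $2i(v)$ if not. Keep the remaining cells as cells, and group the other elements by rank. This is a grading of height $2L$. The first positions that fall in remaining cells have probability at least $K^{-O(\rho_*)}$ in the original instance, and by (F2) they are covered by $K^{t_1+O(a)}$ pieces. Lemma~\ref{lem:hard} gives $g_1(t_1)-\lambda\lg L\le\gamma t_1+O(a)$. This contradicts \eqref{eq:type} if the constant in the definition of $L$ is large enough.

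For the last claim, cells of $A$ with equal rank in one of the gradings lie in a single cell of that grading. By our measure bounds, it contains at most $K^{O(a)}$ possible shared cells.
\end{proof}

View $A$ as a path that spends time $1/L$ on each element, and mark a uniform point in the interval of the shared cell. For $w\in\{\pi,\tau\}$, let $\Delta_w(r)$ be $r$ minus the cost of $w[r]$ at this point. Then $\Delta_w(0)=0$ and $\Delta_w(h_1(t_1))\le O(a/\lambda)$. By (F1), whp $\Delta_w(r')\ge\Delta_w(r)-o(1)$ for all $r\le r'$. Condition on this.

Divide $[t_0+5s,t_1-s]$ at grid points into $O(1/\lambda)$ nearly equal intervals. If there are enough of them, then over one interval both $\Delta_\pi(h_1(t))$ and $\Delta_\tau(h_1(t))$ increase by at most $a/10$. Condition on the most likely such interval, and on which function is smaller at its left end. By exchanging the two pairs of paths if necessary, assume that $\Delta_\pi$ is the smaller. Let $[t_2,t_3]$ be the first half of the interval, rounded to the grid. Then $t_3-t_2=\Omega(\lambda)$.

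\subsection{Entropy Lemma and Proof of Lemma~\ref{lem:exp}}

In the next lemma, prefix lengths, costs and entropies are measured in bits. Thus $f[r]$ is the string of the first $r$ binary digits of $f$. For a path $\Gamma$ with a marked point, $c_\Gamma(f[r])$ is $-\log_2$ of the length of the piece of $f[r]$ containing that point. Conditioning on $\Gamma$ reveals the path but not its marked point.

\begin{lemma}[Entropy Lemma]\label{lem:ent}
For every $\xi>0$ there are an integer $b$ and $\delta>0$ such that the following holds for large $N$. Let $\tau,\pi,x_1,x_2$ be monotone maps from a finite poset to $[0,1)$. Let $P_1,P_2,A$ be random paths with marked points at which they take the same value. Let $d\ge0$ and $0\le r^-\le r^+\le10N$ be integers with $b\mid r^+-r^-$. For $i=1,2$ put
\[
r_i(r)=\min\{j:c_{P_{3-i}}(x_i[j])\ge c_{P_{3-i}}(\tau[r])\},\qquad
B_r=\bigl(\tau[r],\ \pi[r+d],\ x_1[r_1(r)],\ x_2[r_2(r)]\bigr).
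\]
Assume that the law of each marked point given its path has expected relative entropy at most $\delta N$ from the uniform law. Assume also that always, for $i=1,2$ and all $r\in[r^-,r^+]$:
\begin{enumerate}[label=(\roman*)]
\item $r_i(r+b)$ and $c_{P_i}(\tau[r])$ are at most $10N$;
\item $c_{P_i}(\pi[r+d])\le c_{P_i}(\tau[r])$;
\item $c_{P_i}(x_i[r_i(r+b)])\le c_{P_i}(\tau[r])$;
\item $c_A(\tau[r+b])\le c_A(\pi[r+d])$;
\item for a fixed $\ell\le10N$, the path $A$ is constant on dyadic intervals of length $2^{-\ell}$, and along $A$ each $x_i$ varies by at least $2^{-\ell-\delta N}$ on every dyadic interval of length at least $2^{-\ell+\delta N}$.
\end{enumerate}
If $Z$ is a random variable determined by $(\Gamma,\tau[r^-])$ for each $\Gamma\in\{P_1,P_2,A\}$, then
\[
\Ent(B_{r^+}\mid Z)\ge\sum_{\Gamma\in\{P_1,P_2,A\}}\Bigl(\E\,c_\Gamma(\tau[r^+])-\Ent(B_{r^-}\mid\Gamma)\Bigr)-\xi N .
\]
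\end{lemma}

Informally, $\tau$ is a clock for $P_1$ and $P_2$, the path $P_i$ keeps $x_i$ fixed, and $A$ moves while the clock stands still. The conclusion is that the entropies along the three paths add up. The proof is in Section~\ref{sec:ent}.

We apply the lemma in the quotient by $J_{t_1}$, with $N=\log_2K$, reading the rank of each tower at $t_1$ as a binary fraction. Choose $\xi$, in terms of $\lambda$ and $\zeta$ only, so that $\xi<\zeta(t_3-t_2)/2$. We now return to units of $N$ bits, in which $b$ is $o(1)$. Take $r^-=h_1(t_2)$, take $r^+$ to be $h_1(t_3)$ rounded up, take $d=a/2$ rounded down, and let $Z$ be the cell of $Z^\tau_{t_2}$.

\paragraph{Checking the hypotheses.} The relative entropies are $O(a)$, since all our conditioning has probability $K^{-O(a)}$. Lemma~\ref{lem:chain} gives (v) with $O(a/\lambda)$ in place of $\delta$. Both suffice for small $a$. Condition (iv) holds because the choice of the interval gives $\Delta_\pi(r+d)\le\Delta_\tau(r+b)+a/10+o(1)$. Here \eqref{eq:h} ensures that $r+d$ stays within the range of that interval.

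For (ii), let $t$ be the first grid point with $h_1(t)\ge r+d$. Then $h_1(t)-a\le r$, so by Lemma~\ref{lem:sep} the cost of $\tau[r]$ exceeds $t+\kappa_1$. By \eqref{eq:own}, the cost of $\pi[r+d]$ is at most $t+o(1)$.

For (iii), let $t$ be the last grid point with $h_1(t)\le r$. By \eqref{eq:h}, $\tau[r+b]$ is a prefix of the rank at a grid point at most $t+CM_1a$. Its cost on $P_{3-i}$ is therefore at most $t+CM_1a<t+\kappa_2$. Lemma~\ref{lem:sep} now gives $r_i(r+b)\le h_2(t)$. So on $P_i$ the cost of $x_i[r_i(r+b)]$ is at most $t+o(1)$, while that of $\tau[r]$ exceeds $t+\kappa_1$. These bounds also give (i).

\paragraph{The contradiction.} On $P_i$, the cost of $\tau[r^+]$ is at least $t_3$. Also $\Ent(B_{r^-}\mid P_i)\le t_2+O(a)$, because every prefix in $B_{r^-}$ has cost at most $t_2+O(a)$. On $A$, the cost of $\tau[r^+]$ is at least $h_1(t_3)-O(a/\lambda)$. Also $\Ent(B_{r^-}\mid A)\le h_1(t_2)+O(a/\lambda)$, because the four prefixes are monotone along $A$ and have at most this length. Put $t^*=t_3-t_2$ and $h^*=h_1(t_3)-h_1(t_2)$. Lemma~\ref{lem:ent} yields
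\[
\Ent(B_{r^+}\mid Z)\ge2t^*+h^*-\xi-O(a/\lambda).
\]
On the other hand, $B_{r^+}$ is determined by its prefix lengths and the shared cell of $J_{t_4}$, for a grid point $t_4=t_3+O(a)$. This cell has measure at least $K^{-g_0(t_4)-O(a)}$ and lies in $Z$. So by \eqref{eq:type},
\[
\Ent(B_{r^+}\mid Z)\le g_0(t_4)-g_1(t_2)+O(a)\le\gamma t^*+\lambda h^*+O(a).
\]
Since $h^*\ge t^*-O(a)$ by \eqref{eq:h}, we get $\zeta t^*\le(3-\lambda-\gamma)t^*\le\xi+O(a/\lambda)$. This is false for small $a$, which proves Lemma~\ref{lem:exp}.

\section{Three Directions Force Three Dimensions}\label{sec:ent}

It remains to prove Lemma~\ref{lem:ent}. In this section $O(\cdot)$ hides numerical constants. We choose $b$ large in terms of $\xi$, and then $\delta$ small in terms of $b$. We pass from $B_{r^-}$ to $B_{r^+}$ in \emph{steps} $r\to r+b$. In most steps $A$ is almost a straight line, so we can project along it and compare $P_1$ and $P_2$ in a plane.

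\subsection{The Chain Is Almost Straight at Most Depths}

Let $I_j$ be the dyadic interval of length $2^{-j}$ containing the marked point of $A$; we call $j$ its \emph{depth}. Let $v_i(I)$ be the maximum minus the minimum of $x_i$ along $A$ on $I$. Put $q=2b^2$ and $\ell'=\ell-\lceil\delta N\rceil$. A depth $j\le\ell'-q$ is \emph{smooth} if, for $i=1,2$,
\[
\sum_{I'}\left|\frac{v_i(I')}{v_i(I_j)}-2^{-q}\right|\le\delta^{1/4},
\]
where $I'$ ranges over the $2^q$ dyadic subintervals of $I_j$ at depth $j+q$. All other depths up to $\ell$ are \emph{rough}. At a smooth depth, monotonicity shows that $x_i$ is within $O(2^{-q})v_i(I_j)$ of an affine function of slope $2^jv_i(I_j)$ on $I_j$.

\begin{lemma}\label{lem:smooth}
The expected number of rough depths is $O(q\sqrt\delta N)$. There is a random variable of entropy at most $\xi N/10$ that determines all slopes $2^jv_i(I_j)$ with $j\le\ell'$, up to a factor $1+O(2^{-b^2})$.
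\end{lemma}
\begin{proof}
If $\ell'<0$ there is nothing to prove. Given $A$, let $p$ be the law of the marked point. By (v) and the relative entropy assumption,
\[
\E\log_2\frac{p(I_{\ell'})}{2^{-\ell'}}\le\delta N,\qquad
\E\log_2\frac{p(I_{\ell'})}{v_i(I_{\ell'})}\le4\delta N .
\]
Expand both by the chain rule over depths. The $v_i$-values of two halves sum to at most that of the whole, and $v_i(I_0)\le1$, so every term is nonnegative. Group the terms in runs of $q$ and apply Pinsker's inequality, placing any missing mass on a dummy outcome. It follows that the conditional law of $I_{j+q}$ given $I_j$ is near both the uniform law and $v_i(\cdot)/v_i(I_j)$: the expected squared $\ell_1$-distances sum over $j$ to $O(q\delta N)$. Markov's inequality gives the first claim.

Let $\psi_j=\log_2(2^jv_i(I_j))$ and $\psi_{-1}=0$. The increments of $\psi$ are at most $1$, and at most $O(\delta^{1/4})$ at smooth depths. Also $\psi_{\ell'}\ge-3\delta N$. So $\psi$ has expected total variation $O(q\delta^{1/4}N)$. Round it to a grid of spacing $2^{-b^2}$. By averaging over shifts of the grid, for some shift the rounded increments form an integer vector with expected $\ell_1$-norm $O(2^{b^2}q\delta^{1/4}N)$. This vector has $O(N)$ entries, so its entropy divided by $N$ tends to zero with $\delta$.
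\end{proof}

Let $j(r)$ be the least $j$ such that, on $I_j$, each of the four functions varies by at most $2^{-k}$, where $k$ is its number of digits in $B_r$. Then $j(r)\le\ell$ is nondecreasing in $r$. Given $A$, $B_r$ and $j(r)$, the interval $I_{j(r)}$ has $O(1)$ possible values. Indeed, if $j(r)>0$, its parent contains an endpoint of the piece of one of the four prefixes.

Call the step $r\to r+b$ \emph{good} if $j(r+b)=j(r)$, or if $j(r)$ is smooth and $r_i(r+b)-r_i(r)\le b^2$ for both $i$. The other steps are \emph{bad}. Bad steps have distinct values of $j(r)$, so by (i) their expected number is $O(q\sqrt\delta N+N/b^2)$.

Let $\Omega$ consist of the slope information from Lemma~\ref{lem:smooth}, the set of good steps, and the values $r_1(r),r_2(r),j(r)$ at the ends of all steps. The last three are nondecreasing sequences of $O(N/b)$ integers in $[0,10N]$. Hence
\[
\Ent(\Omega)\le\xi N/10+O(Nb^{-1}\log b)\le\xi N/6 .
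\]

\subsection{One Step}

Fix a step and condition on a value of $(Z,\Omega,B_r)$. Write $B'=B_{r+b}$.

\begin{lemma}\label{lem:step}
We have $\Ent(B')\ge\Ent(B'\mid P_1)+\Ent(B'\mid P_2)+\Ent(B'\mid A)-O(1)$ if the step is good. If it is bad, the same holds with $O(b)$ in place of $O(1)$.
\end{lemma}
\begin{proof}
An interval meets at most two pieces of a monotone function that are at least as long as itself. Together with (ii)--(iv) and the minimality of $r_i$, this gives four facts.
\begin{enumerate}[label=(\arabic*)]
\item Given $P_i$ and $\tau[r+b]$, the tuple $B'$ has $O(1)$ possible values.
\item Given $P_i$, the prefix $x_i[r_i(r+b)]$ has at most two possible values.
\item Given $P_i$ and $x_{3-i}[r_{3-i}(r+b)]$, the prefix $\tau[r+b]$ has at most two possible values.
\item Given $A$, the prefix $\tau[r+b]$ has at most two possible values.
\end{enumerate}
By (1), $\Ent(B'\mid P_i)\le b+O(1)$. This proves the claim for bad steps.

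Now let the step be good, and put $y_i=\lfloor2^{r_i(r+b)}x_i\rfloor$. If $j(r+b)=j(r)$, then each $y_i$ varies by $O(1)$ on $I_{j(r)}$. Otherwise each $y_i$ varies by $O(2^{b^2})$ there, and is within $O(1)$ of an affine function whose slope $\Omega$ determines up to a factor $1+O(2^{-b^2})$. In either case, after exchanging the indices $1$ and $2$ if necessary, $\Omega$ determines some $\sigma\in[0,1]$ such that $y=\lfloor y_2-\sigma y_1\rfloor$ takes $O(1)$ values on $I_{j(r)}$.

Let $Q=(\tau[r+b],y)$, which is a function of $B'$. By (4), $\Ent(Q\mid A)=O(1)$, and so
\begin{equation}\label{eq:proj}
\Ent(B')=\Ent(Q)+\Ent(B'\mid Q)\ge\Ent(Q)+\Ent(B'\mid A)-O(1).
\end{equation}
Let $\widehat P_i=(P_i,y_i)$. Given $\widehat P_1$, the possible values of $Q$ form a sequence that is nondecreasing in both coordinates. By (1) and (3), each value of either coordinate occurs $O(1)$ times in it. Given $\widehat P_2$, they form a sequence that is nondecreasing in the first coordinate and nonincreasing in the second. Any two points common to such sequences agree in a coordinate. So all common points lie in one row or one column, and there are $O(1)$ of them.

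Resample $\widehat P_1$ and $\widehat P_2$ independently given $Q$. Then $\Ent(Q\mid\widehat P_1,\widehat P_2)=O(1)$, and conditional independence gives $I(Q;\widehat P_1,\widehat P_2)\le I(Q;\widehat P_1)+I(Q;\widehat P_2)$ for the mutual information. Rearranging, and using (1) and (2),
\[
\Ent(Q)\ge\Ent(Q\mid\widehat P_1)+\Ent(Q\mid\widehat P_2)-O(1)\ge\Ent(B'\mid P_1)+\Ent(B'\mid P_2)-O(1).
\]
Substitute this into \eqref{eq:proj}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:ent}}

Given $\Omega$, each $B_{r+b}$ determines $B_r$. Average Lemma~\ref{lem:step} and sum over the steps. The total error is $O(N/b)+O(b)\cdot O(q\sqrt\delta N+N/b^2)\le\xi N/4$. Since $(\Gamma,B_{r^-})$ determines $Z$, the chain rule gives
\[
\Ent(B_{r^+}\mid Z)\ge\sum_\Gamma\Ent(B_{r^+}\mid B_{r^-},\Gamma,\Omega)-\xi N/4
\ge\sum_\Gamma\Bigl(\Ent(\tau[r^+]\mid\Gamma)-\Ent(B_{r^-}\mid\Gamma)\Bigr)-3\Ent(\Omega)-\xi N/4 .
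\]
The relative entropy assumption gives $\Ent(\tau[r^+]\mid\Gamma)\ge\E\,c_\Gamma(\tau[r^+])-\delta N$. The errors add up to at most $\xi N$, which completes the proof.

\end{document}
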